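# Simple C\*-algebras of stable rank one have coronas of real rank zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $M(B)/B$ has real rank zero for every σ-unital simple C\*-algebra $B$ of stable rank one. Nothing is assumed about traces, comparison, projections, K-theory or nuclearity. It follows that the corona of every σ-unital simple $\mathcal Z$-stable C\*-algebra has real rank zero. The bound on the stable rank is sharp: there is a unital simple AH algebra with a unique tracial state and stable rank two whose stable corona does not have real rank zero.

## 1. Introduction

For a C\*-algebra $B$, let $M(B)$ be the multiplier algebra, $Q(B)=M(B)/B$ the corona, and $\pi\colon M(B)\to Q(B)$ the quotient map. A unital C\*-algebra has *stable rank one* if its invertible elements are dense [Ri]. It has *real rank zero* if its invertible self-adjoint elements are dense in its self-adjoint elements [BP1]. In the non-unital case both notions refer to the unitization.

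### Previous results

The corona of a σ-unital simple C\*-algebra $B$ was known to have real rank zero in the following cases.

1. $B$ is purely infinite (Zhang [Zh, Corollary 2.6]).
2. $B$ has continuous scale, in which case $Q(B)$ is simple and purely infinite (Lin [L1, L3]).
3. $B$ has stable rank one and real rank zero (Lin [L2, Theorem 15]).
4. $B=A\otimes\mathcal K$, where $A$ is unital, separable, simple and $\mathcal Z$-stable, has a unique tracial state, and has tracial rank zero after tensoring with a UHF algebra (Lin and Ng [LN]). This includes $A=\mathcal Z$.
5. $B$ is separable and has stable rank one, strict comparison, almost divisibility and quasicontinuous scale (Ng [Ng]).

Case 5 is the strongest extension of the Lin–Ng theorem known to me. For $B=A\otimes\mathcal K$ with $A$ unital, quasicontinuous scale forces $A$ to have only finitely many extremal traces.

Two other results are related. Thiel [Th] found non-simple algebras of real rank zero whose coronas do not have real rank zero. Fu [Fu] proved that the tracial sequence algebra of a separable simple C\*-algebra of stable rank one has real rank zero.

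### New results

**Theorem A.** *If $B$ is a σ-unital simple C\*-algebra of stable rank one, then $Q(B)$ has real rank zero.*

This contains cases 3, 4 and 5, and removes all their hypotheses except stable rank one. It allows arbitrary trace simplices. It also covers algebras without strict comparison, such as stabilized Villadsen algebras of the first type, which have stable rank one by [EHT].

Every simple $\mathcal Z$-stable C\*-algebra is purely infinite or has stable rank one ([Rø2] in the unital case, [FLL] in general). Theorem A and case 1 therefore give:

**Corollary.** *The corona of every σ-unital simple $\mathcal Z$-stable C\*-algebra has real rank zero.*

We deduce Theorem A from a stronger statement about $M(B)$ itself. Write $x=x_+-x_-$ for the decomposition of a self-adjoint element into its positive and negative parts.

**Theorem B.** *Let $B$ be a non-unital σ-unital simple C\*-algebra of stable rank one. Let $h\in M(B)$ be self-adjoint with $0\in\operatorname{sp}(\pi(h))$, and let $\varepsilon>0$. Then there is a projection $p\in M(B)$ with*
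$$p\,(h-\varepsilon)_+=(h-\varepsilon)_+,\qquad p\,(h+\varepsilon)_-=0 .$$
*Moreover, there is an invertible self-adjoint $h'\in M(B)$ with $\|h-h'\|\le 2\varepsilon$.*

Theorem A fails at the next value of the stable rank, even for nuclear algebras with a unique trace.

**Theorem C.** *There is a unital separable simple AH algebra $A$ with a unique tracial state and stable rank two such that $Q(A\otimes\mathcal K)$ does not have real rank zero.*

Section 5 gives further consequences. For $B$ as in Theorem B, every ideal $J$ of $M(B)$ properly containing $B$ has $K_1(J)=0$. For the smallest such ideal in case 4, this is the main technical theorem of [LN]. We also extend Theorem A to separable algebras with finitely many ideals.

### Method

We do not analyse the ideals of $M(B)$. An algebraic lemma (Section 2) lets us modify a self-adjoint multiplier so that its approximate kernel fits into any prescribed small hereditary subalgebra, apart from a piece that is already far away. A congruence then moves the whole approximate kernel far away (Section 3). Iterating and taking a strict limit removes it (Section 4).

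The general idea of sending an obstruction to infinity in a multiplier algebra goes back at least to Elliott [El]. The example in Theorem C adapts the twisted point evaluations and the Euler class argument of Villadsen [Vi].

We use freely that stable rank one passes to matrix algebras, stabilizations, quotients and hereditary subalgebras [Ri, BP2], and that real rank zero passes to quotients and hereditary subalgebras [BP1]. Ideals are closed and two-sided unless stated otherwise.

## 2. A self-adjoint stable range lemma

**Lemma 1.** *Let $E$ be a unital C\*-algebra, $h\in E_{sa}$ and $a\in E_+$. If $h^2+a$ is invertible, then so is $h+ia$.*

*Proof.* Represent $E$ faithfully and unitally on a Hilbert space. Suppose that $(h\pm ia)\xi_n\to0$ for unit vectors $\xi_n$. Taking the imaginary part of the inner product with $\xi_n$ gives $\langle a\xi_n,\xi_n\rangle\to0$. Hence $a\xi_n\to0$, and then $h\xi_n\to0$. This contradicts the invertibility of $h^2+a$. So $h+ia$ and its adjoint are both bounded below. ∎

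The next lemma is a self-adjoint variant of Bass's shortening of unimodular rows. It also resembles the reduction to a single input by feedback in linear control theory (Heymann's lemma).

**Lemma 2.** *Let $E$ be a unital C\*-algebra, and let $d\in E_+$ be such that $\overline{dEd}$ has stable rank one. Let $I$ be the ideal generated by $d$. Suppose that $h\in E_{sa}$, $a\in E_+$ and $v_1,\dots,v_n\in\overline{dE}$, and that*
$$h^2+a+\sum_{j=1}^n v_j^*v_j$$
*is invertible. Then there are a self-adjoint $h'\in h+I$ and a single element $v\in\overline{dE}$ such that $h'^2+a+v^*v$ is invertible.*

*Proof.* It suffices to treat $n=2$. Indeed, that case, applied with $a+\sum_{j\ge3}v_j^*v_j$ in place of $a$, reduces $n$ by one.

Put $C=\overline{dEd}+\mathbb C1$. Then $M_2(C)$ has stable rank one, and $C\,\overline{dE}\subseteq\overline{dE}$. Let $V$ be the column with entries $v_1,v_2$. By Lemma 1,
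$$g=h+ia+iV^*V$$
is invertible. The matrix $G=Vg^{-1}V^*$ belongs to $M_2(C)$.

Since $M_2(C)$ has stable rank one, there are invertible $K\in M_2(C)$, arbitrarily close to $\operatorname{diag}(i,-2i)$, for which $K^{-1}+G$ is invertible. For such $K$, the matrix $1+KVg^{-1}V^*$ is invertible. Hence $1+g^{-1}V^*KV$ is invertible, and so is
$$z=g+V^*KV=h+ia+V^*(K+i)V .$$

Write $K+i=X+iY$ with $X,Y\in M_2(C)$ self-adjoint. As $Y$ is close to $\operatorname{diag}(2,-1)$, we may assume that $Y_{11}\ge1$ and $Y_{22}\le0$. Define two rows over $C$ by
$$r=\big(Y_{11}^{1/2},\ Y_{11}^{-1/2}Y_{12}\big),\qquad s=\big(0,\ (Y_{21}Y_{11}^{-1}Y_{12}-Y_{22})^{1/2}\big).$$
Then $Y=r^*r-s^*s$. The elements $x=rV$ and $y=sV$ lie in $\overline{dE}$, and
$$V^*YV=x^*x-y^*y=(x+y)^*(x-y)+(x^*y-y^*x).$$

Set
$$h'=h+V^*XV+i(x^*y-y^*x),\qquad v=x-y .$$
Then $h'$ is self-adjoint, $h'-h\in I$, $v\in\overline{dE}$, and
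$$z=h'+ia+i(x+y)^*v .$$
Since $z$ is invertible, the elements $h'$, $a^{1/2}$ and $v$ generate $E$ as a left ideal. Therefore $h'^2+a+v^*v$ is invertible. ∎

## 3. Moving the approximate kernel

In this section and the next, $B$ is a non-unital σ-unital simple C\*-algebra of stable rank one, and $M=M(B)$. We represent $M$ faithfully and unitally on a Hilbert space $\mathcal H$. For $\delta>0$ put
$$\chi_\delta(\lambda)=\max\{-1,\min\{1,\lambda/\delta\}\}.$$

For a self-adjoint contraction $h\in M$, define the hereditary subalgebra
$$W(h)=\overline{(1-h^2)M(1-h^2)} .$$
It is invariant under left and right multiplication by $h$. If $k$ is a self-adjoint contraction in $h+W(h)$, then $1-k^2\in W(h)$, and hence
$$W(k)\subseteq W(h). \tag{1}$$

**Lemma 3.** *Let $h\in M$ be a self-adjoint contraction with $0\in\operatorname{sp}(\pi(h))$. Let $b\in B$ be a positive contraction, and let $0<\varepsilon\le1$. Then there is a self-adjoint contraction $k\in h+W(h)$ such that $0\in\operatorname{sp}(\pi(k))$ and*
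$$\|bx\|\le\varepsilon\|x\|\qquad\text{for all }x\in W(k).$$

*Proof.* Put
$$\eta=\varepsilon/5,\quad w=1-h^2,\quad W=W(h),\quad E=C^*(1,h)+W,\quad D=W\cap B .$$
Then $E$ is a unital C\*-subalgebra of $M$, and $W$ and $D$ are ideals of $E$. Being hereditary in $B$, the algebra $D$ is simple and has stable rank one. Since $0\in\operatorname{sp}(\pi(h))$, we have $\pi(w)\ne0$.

*Step 1: a subspace on which $b$ is small.* Let
$$y=w(1-\eta^{-2}b^2)w,\qquad a=wy_+w\in W_+,\qquad \mathcal L=\overline{a\mathcal H}.$$
For a vector of the form $\xi=wy_+\zeta$ we have
$$\|\xi\|^2-\eta^{-2}\|b\xi\|^2=\langle y\,y_+\zeta,\,y_+\zeta\rangle\ge0 .$$
Consequently
$$\|b\xi\|\le\eta\|\xi\|\qquad(\xi\in\mathcal L). \tag{2}$$
Also $\pi(a)=\pi(w)^4$. Thus $a\neq0$ and $a-w^4\in D$.

The algebra $\overline{aBa}$ is nonzero and contained in $D$. By functional calculus it contains positive contractions $d\ne0$ and $d_1$ with $dd_1=d$. Put $c=(1-d_1)a$. Then
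$$dc=0,\qquad c-w^4\in D,\qquad c\mathcal H\subseteq\mathcal L,\qquad d\mathcal H\subseteq\mathcal L. \tag{3}$$

*Step 2: applying Lemma 2.* The element $h^2+w^8$ is positive and invertible, and $c^*c-w^8\in D$. Hence $h^2+c^*c+f$ is invertible, where $f=|c^*c-w^8|\in D_+$.

Since $D$ is simple, $f$ is a limit of finite sums $\sum_j x_j^*d^2x_j$ with $x_j\in D$. So there are $v_1,\dots,v_n\in dD$ such that $h^2+c^*c+\sum_j v_j^*v_j$ is invertible.

The algebra $\overline{dEd}=\overline{dDd}$ has stable rank one. Lemma 2 therefore gives a self-adjoint $h_1\in h+D$ and an element $v\in\overline{dE}\subseteq D$ such that $h_1^2+c^*c+v^*v$ is invertible.

Put $t=c+v$. By (3) we have $v^*c=0$, so $t^*t=c^*c+v^*v$. Thus, for some $\gamma>0$,
$$t\mathcal H\subseteq\mathcal L,\qquad t-w^4\in D,\qquad \gamma\|\zeta\|\le\|h_1\zeta\|+\|t\zeta\|\quad(\zeta\in\mathcal H). \tag{4}$$

*Step 3: a congruence.* Write $1-(1-h_1^2)^4=rh_1$, where $r$ is a polynomial in $h_1$, and put
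$$T=t+rh_1 .$$
Modulo $D$ we have $T\equiv w^4+(1-w^4)=1$. Since $D$ has stable rank one, there is an invertible $S\in1+D$ with $\|S-T\|\le\eta\gamma$. Define
$$h_2=(S^{-1})^*h_1S^{-1}.$$
This is a self-adjoint element of $h+D$. Choose $0<\delta\le1$ with $(\|r\|+\eta)\|S\|\delta\le\eta$. We claim that
$$\|\xi\|=1\ \text{ and }\ \|h_2\xi\|\le\delta\quad\Longrightarrow\quad\|b\xi\|\le\varepsilon. \tag{5}$$

Let $\xi$ be such a vector and put $\zeta=S^{-1}\xi$. Then $h_1\zeta=S^*h_2\xi$, so $\|h_1\zeta\|\le\|S\|\delta$. We have
$$\xi-t\zeta=rh_1\zeta+(S-T)\zeta .$$
By (4),
$$\|\xi-t\zeta\|\le\|r\|\,\|h_1\zeta\|+\eta\big(\|h_1\zeta\|+\|t\zeta\|\big)\le\eta\,(1+\|t\zeta\|).$$
It follows that $\|t\zeta\|\le(1+\eta)/(1-\eta)\le2$, and then that $\|\xi-t\zeta\|\le3\eta$. Since $t\zeta\in\mathcal L$, inequality (2) gives
$$\|b\xi\|\le\|\xi-t\zeta\|+\|bt\zeta\|\le3\eta+2\eta=\varepsilon .$$
This proves (5).

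*Step 4: conclusion.* Let $k=\chi_\delta(h_2)\in E$. In $E/W$, the elements $h_2$ and $h$ have the same image, and this image has square $1$. Since $\chi_\delta(\pm1)=\pm1$, we get $k\in h+W$. Also $\pi(k)=\chi_\delta(\pi(h))$, so $0\in\operatorname{sp}(\pi(k))$.

Every $x\in W(k)$ has range in $\overline{(1-k^2)\mathcal H}$. This space is contained in the spectral subspace of $h_2$ for $[-\delta,\delta]$. Hence (5) gives $\|bx\|\le\varepsilon\|x\|$. ∎

## 4. Proofs of Theorems A and B

*Proof of Theorem B.* Fix a strictly positive contraction $b\in B$, and let $h_0=\chi_\varepsilon(h)$. Then $0\in\operatorname{sp}(\pi(h_0))$. Repeated use of Lemma 3 gives self-adjoint contractions $h_n\in h_{n-1}+W(h_{n-1})$, for $n\ge1$, such that $0\in\operatorname{sp}(\pi(h_n))$ and
$$\|bx\|\le\|x\|/n\qquad(x\in W(h_n)).$$
By (1), the algebras $W(h_n)$ decrease. So $h_m-h_n\in W(h_n)$ whenever $m\ge n\ge 0$. For $m\ge n\ge1$ it follows that
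$$\|b(h_m-h_n)\|\le2/n,\qquad \|b(1-h_n^2)\|\le1/n .$$

The sequence $(h_n)$ is bounded and self-adjoint, and $Bb$ is dense in $B$. By the first estimate, $(h_n)$ converges strictly to a self-adjoint $s\in M$. Multiplication is strictly continuous on bounded sets, so the second estimate gives $s^2=1$.

Put $y_1=(h-\varepsilon)_+$ and $y_2=(h+\varepsilon)_-$. Then
$$h_0y_1=y_1,\qquad h_0y_2=-y_2,\qquad h=y_1-y_2+\varepsilon h_0 .$$
In particular $W(h_0)y_j=0$ for $j=1,2$. Hence $h_ny_j=h_0y_j$ for all $n$, and in the limit
$$sy_1=y_1,\qquad sy_2=-y_2 .$$
Thus $p=(1+s)/2$ is the required projection.

Finally, let $h'=y_1-y_2+\varepsilon s$. Then $\|h-h'\|\le2\varepsilon$ and $h'^2=(y_1+y_2+\varepsilon)^2\ge\varepsilon^2$. ∎

*Proof of Theorem A.* We may assume that $B$ is non-unital. Let $x\in Q(B)$ be self-adjoint and not invertible, and let $h$ be a self-adjoint lift. By Theorem B, $h$ is a limit of invertible self-adjoint elements. Hence so is $x$. ∎

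## 5. Consequences

We use two standard facts. The multiplier algebra of a stable C\*-algebra has zero K-theory [Bl, Proposition 12.2.1]. A full hereditary subalgebra has the same K-theory as the ambient algebra, with no countability assumption [Ex].

**Corollary 4.** *Let $B$ be a non-unital σ-unital simple C\*-algebra of stable rank one.*

*(a) If $J$ is an ideal of $M(B)$ properly containing $B$, then every projection in $M(B)/J$ lifts to a projection in $M(B)$.*

*(b) If $H$ is a hereditary subalgebra of $M(B)$ not contained in $B$, then $K_1(H)=0$. This applies to $M(B)$ and to every ideal as in (a).*

*(c) Every self-adjoint $h\in M(B)$ with $\operatorname{sp}(h)=\operatorname{sp}(\pi(h))$ is a norm limit of self-adjoint multipliers with finite spectrum.*

*(d) $M(B)$ has real rank at most one.*

*Proof.* (a) Let $q\in M(B)/J$ be a projection, and let $x$ be a self-adjoint lift of $2q-1$. By functional calculus there are positive contractions $j,j_1\in J$ with $j\notin B$ and $j_1j=j$. Then $h=(1-j_1)x(1-j_1)$ also lifts $2q-1$. Since $hj=0$, the element $\pi(h)$ is not invertible.

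Take $p$ from Theorem B with $\varepsilon=1/2$. Its image $\bar p$ in $M(B)/J$ satisfies $\bar pq=q$ and $\bar p(1-q)=0$. So $\bar p=q$.

(b) View $M(B)$ as a corner of $N=M(B\otimes\mathcal K)$, and let $J$ be the ideal of $N$ generated by $H$. It properly contains the simple essential ideal $B\otimes\mathcal K$. By (a), applied to all matrix algebras over $B\otimes\mathcal K$, the map $K_0(N)\to K_0(N/J)$ is onto. Hence $K_1(J)$ embeds in $K_1(N)=0$. Finally, $K_1(H)\cong K_1(J)$.

(c) We may assume $0\le h\le1$. Fix $n$. For $j=1,\dots,n$ there is a projection $p_j\in M(B)$ such that, in a faithful representation,
$$1_{((j+1/3)/n,\ \infty)}(h)\le p_j\le 1_{[(j-1/3)/n,\ \infty)}(h).$$
This follows from Theorem B if $j/n\in\operatorname{sp}(h)$, and from continuous functional calculus otherwise. Then $p_1\ge\dots\ge p_n$. So $\frac1n\sum_jp_j$ has finite spectrum, and it is within $2/n$ of $h$.

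(d) We must approximate a given self-adjoint pair $(x,y)$ by self-adjoint pairs $(x',y')$ with $x'^2+y'^2$ invertible. By Theorem A we may assume that $\pi(x)$ is invertible. For small $\lambda>0$, the element $\pi(x+i\lambda y)$ lies in the identity component of the invertible group of $Q(B)$. It therefore lifts to an invertible $g\in M(B)$.

Now $g^{-1}(x+i\lambda y)\in1+B$ is a limit of invertible elements. So there are self-adjoint $x',y'$, arbitrarily close to $x,y$, with $x'+i\lambda y'$ invertible. Then $x'^2+y'^2$ is invertible. ∎

**Corollary 5.** *Let $B$ be a separable C\*-algebra with finitely many ideals. Suppose that each simple subquotient of $B$ has stable rank one or is purely infinite, as happens when $B$ is $\mathcal Z$-stable. Consider the condition*

$$K_0(I/I')\to K_0(B/I')\ \text{ is injective for all ideals } I'\subseteq I \text{ of } B. \tag{$*$}$$

*If $(*)$ holds, then $Q(B)$ has real rank zero. The converse holds when $B$ is stable. In particular, every separable C\*-algebra of stable rank one with finitely many ideals has a corona of real rank zero.*

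*Proof.* For an ideal $I$ of $B$, let $J$ be the kernel of the surjection $M(B)\to M(B/I)$. Then $J$ is a hereditary subalgebra of $M(I)$ containing $I$, and there is an exact sequence
$$0\to J/I\to Q(B)\to Q(B/I)\to0$$
(see [Th, Section 4]). By [LR, Proposition 4] and the six-term sequence, $Q(B)$ has real rank zero if and only if $J/I$ and $Q(B/I)$ do and the map $\iota\colon K_1(J/I)\to K_1(Q(B))$ is injective.

Let $\partial_J\colon K_1(J/I)\to K_0(I)$ and $\partial_B\colon K_1(Q(B))\to K_0(B)$ be the index maps, and let $\kappa\colon K_0(I)\to K_0(B)$ be induced by inclusion. Naturality gives
$$\partial_B\circ\iota=\kappa\circ\partial_J. \tag{6}$$

Assume $(*)$. We induct on the number of ideals, taking $I$ to be a minimal nonzero ideal. Then $Q(B/I)$ has real rank zero by induction. The hereditary subalgebra $J/I$ of $Q(I)$ has real rank zero by Theorem A or by case 1 of the introduction. If $J=I$, we are done.

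If $J\neq I$, then $I$ is non-unital, and we claim that $K_1(J)=0$. When $I$ has stable rank one, this is Corollary 4(b). When $I$ is purely infinite, it is stable and $Q(I)$ is simple [Zh, Rø1]. Then $J$ is full in $M(I)$, so $K_1(J)\cong K_1(M(I))=0$. In both cases $\partial_J$ is injective. By (6) and $(*)$, so is $\iota$.

Conversely, suppose that $B$ is stable and $Q(B)$ has real rank zero. Passing to a quotient, it suffices to check $(*)$ for $I'=0$. The algebras $M(B)$ and $M(B/I)$ have zero K-theory, and hence so does $J$. Thus $\partial_J$ and $\partial_B$ are isomorphisms. Since $\iota$ is injective, (6) shows that $\kappa$ is injective.

Finally, stable rank one implies $(*)$, because unitaries lift from quotients and so the index maps $K_1(B/I)\to K_0(I/I')$ vanish. ∎

## 6. Proof of Theorem C

We first construct a non-unital simple AH algebra $B$ whose corona does not have real rank zero. The algebra $A$ will be stably isomorphic to $B$.

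### The construction

We define closed connected manifolds $Y_m$ and Hermitian vector bundles $F_m$ over $Y_m$ inductively. Start with $Y_1$ a point and $F_1=0$. Given $Y_m$ and $F_m$, put
$$X_m=\{1,\dots,m\}\times[-1,1]\times Y_m,\qquad V_m=\theta\oplus F_m,\qquad B_m=\Gamma(X_m,\operatorname{End}V_m).$$
Here $\theta$ is the trivial line bundle, and pullbacks along coordinate projections are omitted from the notation. Let $N_m$ be the rank of $V_m$, and let $e$ be the constant unit section of $\theta$. All products carry the maximum of fixed metrics on their factors.

Choose a finite subset of $X_m$ that is $1/m$-dense in every component. Let $\rho_m\colon B_m\to M_{r_m}(\mathbb C)$ be the direct sum of the evaluations at these points, with enough repetitions that
$$r_m\ge4^mN_m .$$
Let $L_m$ be the tautological line bundle over $\mathbb{CP}^{r_m}$, and set
$$Y_{m+1}=Y_m\times\mathbb{CP}^{r_m},\qquad F_{m+1}=F_m\oplus(\mathbb C^{r_m}\otimes L_m).$$
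Define an injective \*-homomorphism $\varphi_m\colon B_m\to B_{m+1}$ by
$$\varphi_m(f)(n,t,y,z)=f(n,t,y)\oplus\big(\rho_m(f)\otimes1_{L_m}\big),$$
where $f(m+1,t,y)$ is understood to be $0$. Let $B=\varinjlim B_m$, and regard each $B_m$ as a subalgebra of $B$.

We have $\dim X_m=2N_m-1$. By the Künneth formula, the Euler class of $F_m$ satisfies
$$\operatorname{eul}(F_m)=\prod_{j<m}c_1(L_j)^{r_j}\neq0\quad\text{in }H^*(Y_m;\mathbb Z). \tag{7}$$

The algebra $B$ is simple. Indeed, let $0\ne f\in B_l$. The density condition gives $\rho_m(f)\neq0$ for all large $m$. For those $m$, the image of $f$ in $B_{m+1}$ vanishes nowhere and is therefore full in $B_{m+1}$. Since every nonzero ideal of $B$ meets some $B_l$ nontrivially, simplicity follows.

### The corona of $B$ does not have real rank zero

Let $1_n$ be the unit of $B_n$, and put $p_n=1_n-1_{n-1}$, with $1_0=0$. The $p_n$ are mutually orthogonal projections, and $\sum_np_n=1$ strictly.

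Let $h_n=tp_n\in B_n$, where $t$ denotes the $[-1,1]$-coordinate. The series $h=\sum_nh_n$ converges strictly to a self-adjoint contraction in $M(B)$. For $m\ge n$, over the component $\{n\}\times[-1,1]\times Y_m$ of $X_m$ we have
$$p_ne=e,\qquad h_ne=te. \tag{8}$$

Suppose that $Q(B)$ has real rank zero. Then there is a self-adjoint $k\in M(B)$ with $\|k-h\|<1$ and $\pi(k)$ invertible. Choose $x\in B_+$ with $k^2+x$ invertible. Since $\|p_nxp_n\|\to0$, there is an $n$ for which $p_nk^2p_n$ is invertible in $p_nBp_n$.

We have $1_lk1_lp_n\to kp_n$ in norm as $l\to\infty$. Approximating $1_lk1_l$ for large $l$, we obtain $m\ge n$ and a self-adjoint $f\in B_m$ such that
$$p_nf^2p_n\ \text{ is invertible in }p_nB_mp_n,\qquad \|fp_n-h_n\|<1. \tag{9}$$

Consider the section $\sigma=fe$ over $Z=\{n\}\times[-1,1]\times Y_m$. Since $f$ is self-adjoint, $\langle fe,e\rangle$ is real. So $\sigma$ is a section of the oriented real bundle $R=\mathbb Re\oplus F_m$. By (8) and (9), $\sigma$ vanishes nowhere, and $\|\sigma-te\|<1$ at every point.

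Let $R^\times$ be the complement of the zero section, and let $U\in H^*(R,R^\times;\mathbb Z)$ be the Thom class. On $\partial Z$ we have $t=\pm1$. Hence the straight line from $\sigma$ to $te$ is a homotopy of maps of pairs $(Z,\partial Z)\to(R,R^\times)$, and so $\sigma^*U=(te)^*U$.

Since $\sigma$ maps all of $Z$ into $R^\times$, we have $\sigma^*U=0$. On the other hand, multiplicativity of Thom classes gives
$$(te)^*U=\omega\times\operatorname{eul}(F_m),$$
where $\omega$ generates $H^1([-1,1],\{\pm1\};\mathbb Z)$. This class is nonzero by (7), a contradiction. Thus $Q(B)$ does not have real rank zero.

### The unital algebra

Let $A=M_2(p_1Bp_1)$. It is a unital separable simple AH algebra. By Brown's stable isomorphism theorem [Br], $A\otimes\mathcal K\cong B\otimes\mathcal K$. Since $Q(B)$ is a corner of $Q(B\otimes\mathcal K)$, the algebra $Q(A\otimes\mathcal K)$ does not have real rank zero. By Theorem A, the stable rank of $A$ is at least two.

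Let $\lambda_m$ be the minimum over $X_m$ of $\operatorname{rank}(p_1)/N_m$. Then $\lambda_1=1$ and $\operatorname{rank}\rho_m(p_1)\ge\lambda_mr_m$. Therefore
$$\lambda_{m+1}\ge\frac{\lambda_mr_m}{N_m+r_m}\ge(1-4^{-m})\lambda_m ,$$
and so $\lambda_m\ge2/3$ for all $m$.

The endomorphism algebra of a rank $r$ vector bundle over a compact manifold $X$ has stable rank $\lceil\lfloor\dim X/2\rfloor/r\rceil+1$ [Ni]. On each component of $X_m$, the algebra $M_2(p_1B_mp_1)$ is of this form, with $r\ge N_m$ and $\dim X=2N_m-1$. So it has stable rank at most two. This bound passes to inductive limits [Ri, Theorem 5.1]. Hence $A$ has stable rank exactly two.

It remains to show that $p_1Bp_1$ has a unique tracial state. It has at least one, being a unital inductive limit of algebras with tracial states. Let $f\in p_1B_mp_1$ be a contraction. At each point of $X_{m+1}$, the summand $V_m$ accounts for a fraction at most
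$$N_m/(\lambda_mr_m)\le\tfrac32\,4^{-m}$$
of the rank of $p_1$. So the trace of $\varphi_m(f)$ at that point, divided by the rank of $p_1$, is within $3\cdot4^{-m}$ of the constant $\operatorname{Tr}\rho_m(f)/\operatorname{Tr}\rho_m(p_1)$.

Every tracial state on $p_1B_{m+1}p_1$ is an average of these normalized point traces. Hence any two tracial states of $p_1Bp_1$ differ by at most $6\cdot4^{-m}$ on the unit ball of $p_1B_mp_1$. These algebras increase and have dense union, so the two states coincide. This completes the proof of Theorem C. ∎
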